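\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{corollary}[theorem]{\sc Corollary}
\newcommand{\St}{\operatorname{St}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}

\title[Short laws]{On finite groups in which a Sylow subgroup satisfies a short law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The $p$-length of a finite $p$-soluble group $G$ is the least number of $p$-factors in a normal series of $G$ whose factors are $p$-groups and $p'$-groups. By theorems of Hall--Higman type it is $O(\log n)$ whenever a Sylow $p$-subgroup of $G$ satisfies a power law or a derived law of length $n$.

We show that a polylogarithmic estimate holds for every law of length $n$: the $p$-length is at most $C\log^9(2n)$, where $C$ is an absolute constant. The same bound holds for the Fitting height of a finite soluble group with a law of length $n$. Neither bound can be made smaller than logarithmic. Both remain valid for words that vanish with probability at least $\varepsilon$, with $n/\varepsilon$ in place of $n$.
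\end{abstract}

\maketitle

\section{Introduction}
A law of a group $G$ is a nontrivial reduced word $w$ that takes only the value $1$ on $G$. One expects a finite group with a short law to be built from few nilpotent or semisimple layers. The classical results in this direction are due to Hall and Higman \cite{HH} and, for $p=2$, to Bryukhanova \cite{Br1,Br2}. If a Sylow $p$-subgroup of a finite $p$-soluble group has exponent $p^e$ or derived length $e$, then the $p$-length of the group is bounded by a linear function of $e$. The laws involved have lengths $p^e$ and $4^e$, so in both cases the bound is logarithmic in the length of the law.

For an arbitrary law, Wilson asked whether the $p$-length is bounded at all \cite[Problem 9.68]{Kour}. Khukhro and Shumyatsky \cite{KS} list the cases then known, and point out that (finite exponent)-by-soluble varieties were not among them. The parallel question on the Fitting height of soluble groups with a given law is discussed in \cite{Kh} and \cite{Segal}; for power laws see \cite{FLP2}. The closest published result for general laws that we know is due to Fumagalli, Leinen and Puglisi \cite{FLP1}. It says that the nonsoluble length of a finite group is smaller than the length of any of its laws.

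Our concern is the order of growth: does the logarithmic behaviour found by Hall and Higman persist for all laws? We prove that it does, up to a fixed power. For a finite group $G$, let $\Pr_w(G)$ be the probability that $w$ takes the value $1$ on a uniformly random tuple of elements of $G$.

\begin{theorem}\label{pthm}
There is an absolute constant $C$ with the following property. Let $w$ be a nontrivial reduced word of length $n$, let $0<\varepsilon\le1$, and let $P$ be a Sylow $p$-subgroup of a finite $p$-soluble group $G$. If $\Pr_w(P)\ge\varepsilon$, then the $p$-length of $G$ is at most $C\log^9(2n/\varepsilon)$.
\end{theorem}

\begin{theorem}\label{fthm}
There is an absolute constant $C$ with the following property. Let $w$ be a nontrivial reduced word of length $n$, let $0<\varepsilon\le1$, and let $G$ be a finite soluble group. If $\Pr_w(G)\ge\varepsilon$, then the Fitting height of $G$ is at most $C\log^9(2n/\varepsilon)$.
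\end{theorem}

The case $\varepsilon=1$ contains affirmative answers to the two questions above, but the point of the theorems is the size of the bound. They say that a group of $p$-length $l$ has no law of length less than $\exp(cl^{1/9})$ on its Sylow $p$-subgroups, for large $l$ and an absolute constant $c>0$. The solubility assumption can be removed from Theorem \ref{fthm} as follows.

\begin{corollary}
A finite group with a law of length $n$ has generalized Fitting height $O(\log^{18}(2n))$.
\end{corollary}
To see this, note that every soluble section has Fitting height at most $b=C\log^9(2n)$. By \cite[Corollary 1.2]{KS} the nonsoluble length of a finite group is at most the largest Fitting height of a soluble subgroup. Hence the generalized Fitting height is at most $b+b(b+1)$. This is the only place where the classification of finite simple groups enters.

The exponent $9$ cannot be replaced by a number less than $1$. Indeed, the iterated regular wreath product of $2l$ groups of orders alternately $p$ and $q$ has $p$-length $l$ and Fitting height $2l$, and it satisfies the law $x^{(pq)^l}=1$. We expect the true exponent to be $1$, but we do not prove this.

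Part of the proof resembles an idea from the work of Acciarri and Shumyatsky on coverings of coprime commutators \cite{AS}. They use two facts about a deep abelian layer $P$ of the lower Fitting series. First, the subgroups $[P,x]$ cannot all be cyclic as $x$ runs over a suitable generating set \cite[Lemmas 2.11 and 3.1]{AS}. Second, a large $[P,x]$ supplies too many commutators to fit into few cyclic subgroups. Lemma \ref{small} is similar to the first fact, with ``of dimension at most $m$'' in place of ``cyclic'', and we use a large $[P,x]$ to move a word value out of a given subgroup (Lemma \ref{affine}).

The other device is to perturb one variable of the word inside a normal subgroup, in the spirit of Ab\'ert \cite{Abert} and of \cite{FLP1}. The effect is measured by a Fox derivative. We differentiate at the middle letter, so that the length of the word is halved at each stage of the induction. A density increment argument then shows that each stage uses only polylogarithmically many layers.

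From now on groups are finite, modules are finite-dimensional right modules, and logarithms are to base $2$. Constants implied by $O(\cdot)$ are absolute. Random elements of finite sets are chosen uniformly and independently, and $\E$ denotes expectation.

\section{Preliminaries}
Let $f(m)$ be the largest derived length of a soluble linear group of degree at most $4m$, over any field.

\begin{lemma}[\cite{Newman}]\label{newman}
We have $f(m)=O(\log 2m)$.
\end{lemma}

The next two lemmas are variations on standard arguments.

\begin{lemma}\label{small}
Let a soluble group $K$ act linearly on a space $X\ne0$. Suppose that $K$ is generated by elements $y$ with $\dim[X,y]\le m$. Then $[X,K^{(f(m))}]\ne X$.
\end{lemma}
\begin{proof}
Extend the field and pass to an irreducible quotient of $X$. We may thus assume that the field is algebraically closed and that $K$ is faithful and irreducible. It suffices to show that $\dim X\le4m$, and we may assume that $K$ is nonabelian.

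If $K$ is imprimitive, write $X$ as a direct sum of $s>1$ subspaces that are permuted primitively. One of the given generators $y$ permutes them nontrivially. A soluble primitive permutation group is affine, so $y$ moves at least $s/2$ summands. A cycle of length $c\ge2$ contributes at least $(c-1)\dim X/s$ to $\dim[X,y]$. Hence $m\ge\dim X/4$.

If $K$ is primitive, its abelian normal subgroups are scalar. Let $A/Z(K)$ be a minimal normal subgroup of $K/Z(K)$. Then $A'\le Z(K)=Z(A)$. A nonscalar $b\in A$ is conjugate to $\xi b$ for a scalar $\xi\ne1$. Therefore $\dim[X,b]\ge\dim X/2$ for all $1\ne b\in A$. Choose one of the generators $y$ and an element $a\in A$ with $b=[a,y]\ne1$. Then $\dim[X,b]\le2m$, and the result follows.
\end{proof}

For a subspace $U$ of a nonzero $G$-module $V$ put
$$\rho_G(U)=\max_W\frac{\dim(U\cap W)}{\dim W},$$
where $W$ runs over the nonzero submodules of $V$.

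\begin{lemma}\label{density} With this notation the following statements hold.
\begin{itemize}
\item[(1)] $\E_{e\in G}\dim(U\cap Ye)\le\rho_G(U)\dim Y$ for every subspace $Y$.
\item[(2)] Let $0=V_0<\dots<V_s=V$ be submodules and let $U_i$ be the image of $U\cap V_i$ in $V_i/V_{i-1}$. Then $\rho_G(U)\le\max_i\rho_G(U_i)$.
\item[(3)] Let $W$ attain the maximum defining $\rho_G(U)$, and let $r$ be a linear map on $V$ with $Wr\ne0$. Then $Uer\ne0$ for a proportion at least $\rho_G(U)$ of the elements $e\in G$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) Let $\nu$ be the least number such that $h(Y)=\E\dim(U\cap Ye)-\nu\dim Y$ is nonpositive for all $Y$. We have $h(Y+Y')+h(Y\cap Y')\ge h(Y)+h(Y')$, so the zeros of $h$ are closed under sums. The largest zero is a nonzero submodule. Hence $\nu\le\rho_G(U)$.

(2) For a submodule $W$, define $W_i$ in the same way as $U_i$. Then $\dim W=\sum\dim W_i$ and $\dim(U\cap W)\le\sum\dim(U_i\cap W_i)$.

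(3) Replace $V$ by $W$ and $U$ by $U\cap W$, and write $\rho=\rho_G(U)$. By maximality, the image of $U$ in each nonzero quotient module has relative dimension at least $\rho$. Dually, $\rho_G(U^\perp)\le1-\rho$ in $V^*$. Choose $0\ne\xi\in V^*$ vanishing on the kernel of $r$. By (1), we have $\xi(Ue)=0$ for a proportion at most $1-\rho$ of the elements $e$. For all other $e$ we have $Uer\neq0$.
\end{proof}

Let $T$ be a soluble group. Its lower Fitting series is given by $T_1=T$ and $T_{i+1}=\gamma_\infty(T_i)$; in the notation of \cite{AS}, $T_{i+1}=\delta_i^*(T)$. We call $T_i/T_{i+1}$ the $i$th \emph{layer}. Note that $T_{i+e}\le T_i^{(e)}$ and $[T_{i+1},T_i]=T_{i+1}$. The \emph{depth} of a subgroup $H$ is the largest $k$ with $T_k\not\le H$, and it is $0$ if $H=T$. We write $\St(\cdot)$ for stabilizers in $T$.

A subgroup $H$ \emph{covers} a normal section $M=A/B$ of $T$ if $A\le HB$. If $M$ is elementary abelian, let $U(H,M)\le M^*$ be the annihilator of the image of $H\cap A$. This subspace is $HA$-invariant, and it is nonzero exactly when $H$ does not cover $M$.

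\begin{lemma}\label{affine}
Let $M=A/B$ be elementary abelian, $U=U(H,M)$ and $y\in T$. The probability that $y^a\in H$, for random $a\in A$, is zero if $y\notin HA$. Otherwise it is at most $|U(y-1)|^{-1}$.
\end{lemma}
\begin{proof}
We may assume that $B=1$. The first claim is clear. If $y=hb$ with $h\in H$ and $b\in A$, then $y^a\in H$ if and only if $b[y,a]\in H\cap A$. The map $a\mapsto[y,a](H\cap A)$ is a homomorphism whose image has order $|U(y-1)|$.
\end{proof}

For $k\ge2$, a \emph{$k$-factor} of $T$ is a chief factor $M=A/B$ with $T_{k+1}\le B<A\le T_k$ that is not centralized by $T_{k-1}$. Then $T/C_T(M)$ has Fitting height $k-1$, and $T_{k-1}$ has no nonzero fixed vectors in $M^*$.

\begin{lemma}\label{top}
Let $k\ge2$ and suppose that $H$ does not cover the $k$th layer. Then there is an elementary abelian normal section $M=T_k/B$ which is not covered by $H$ and on which $T_{k-1}$ has no trivial composition factor. In particular, $H$ fails to cover some $k$-factor.
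\end{lemma}
\begin{proof}
The layer is nilpotent, so for some prime $p$ the subgroup $H$ fails to cover its largest elementary abelian $p$-quotient $M$. The group $T_{k-1}$ acts on $M$ as a nilpotent group, and $[M,T_{k-1}]=M$. Therefore the $p'$-part of this nilpotent group has no nontrivial fixed points on $M$. The claim follows by coprime action.
\end{proof}

For the rest of this section, $T$ has Fitting height $h\ge2$ and $V$ is a faithful irreducible $T$-module over $\F_p$ or $\mathbb C$. We attach some subgroups to $V$, following the usual Hall--Higman reduction.

Fix a nontrivial Sylow $q$-subgroup $Q$ of the nilpotent group $T_h$. The prime $q$ differs from the characteristic of $V$. Let $A$ be a Hall $q'$-subgroup of $T_{h-1}$. Since $T_{h-1}$ is metanilpotent, $Q=[Q,A]$ (see \cite[Lemma 2.5]{AS}). So $D=QA$ is normal in $T$ and is generated by $q'$-elements. Fix $N\trianglelefteq T$ minimal subject to $N\le Q$ and $[N,D]\ne1$. By coprime action $[N,D,D]\ne1$, and so $[N,D]=N$.

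Put $N_0=C_N(D)$. By minimality $N/N_0$ is a chief factor of $T$, and $[N,Q]\le N_0\le Z(Q)$. Modulo $[N,Q]$ the group $N$ is abelian and $D$ acts on it coprimely. Since $[N,D]=N$, it follows that $N_0=[N,Q]$. Thus $N/N_0$ and $Q/C_Q(N)$ are elementary abelian, and $D$ acts on both coprimely and without nontrivial fixed points. Consequently all chief factors of $T$ in these two sections are $h$-factors.

Put $Z=N$ if $N_0=1$, and $Z=N_0$ otherwise. In either case $1\ne Z\le Z(Q)$. Over the algebraic closure, $V$ is a direct sum of $Q$-invariant eigenspaces $V_\zeta$ for $Z$. The characters $\zeta$ that occur are called \emph{weights}. They are nontrivial and are permuted by $T$. For $\theta\in V$, let $\supp\theta$ be the set of weights at which $\theta$ has a nonzero component.

For a weight $\zeta$, consider the bilinear pairing $\zeta([x,e])$ on $N\times Q$. Let $X_\zeta$ and $X'_\zeta$ be the quotients of $N$ and $Q$ by its kernels. These are mutually dual $\F_q$-spaces, and they are zero exactly when $N_0=1$. Finally, let
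$$K(\zeta,m)=\langle\, y\in\St(\zeta)\mid \dim[X_\zeta,y]\le m\,\rangle .$$

\begin{lemma}\label{deep}
The subgroup $K=K(\zeta,m)$ has depth at least $h-1-f(m)$.
\end{lemma}
\begin{proof}
Otherwise $D\le T_{h-1}\le K^{(f(m))}$. If $N_0=1$, then $D$ fixes a nontrivial character of $N=[N,D]$, which is impossible. If $N_0\ne1$, then $[X_\zeta,D]=X_\zeta\ne0$, contrary to Lemma \ref{small}.
\end{proof}

\begin{lemma}\label{char}
Let $V$ be complex, with character $\psi$, and let $\zeta$ be a weight. For $y\in T$ and random $t\in T$ we have
$$|\psi(y)|/\psi(1)\le2^{-m/2}+\Pr\bigl(y^t\in K(\zeta,m)\bigr).$$
\end{lemma}
\begin{proof}
The weights form one orbit, and only weights fixed by $y$ contribute to $\psi(y)$. So it suffices to show that the trace $\tau$ of an element $y\in\St(\zeta)$ on $V_\zeta$ satisfies $|\tau|^2\le(\dim V_\zeta)^2/|[X_\zeta,y]|$.

An element of $N$ with nonzero image in $X_\zeta$ has trace zero on $V_\zeta$, because it is $Q$-conjugate there to a nontrivial scalar multiple of itself. Hence among the unitary operators $y^x=y[y,x]$, for $x\in N$, there are $|[X_\zeta,y]|$ that are pairwise orthogonal for the trace inner product. All of them have trace $\tau$. Now apply Bessel's inequality to the identity operator.
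\end{proof}

The following argument imitates Dedekind's proof of the independence of characters.

\begin{lemma}\label{elim}
Let $W$ be a $Q$-submodule of $V$ and let $\zeta$ be a weight occurring in $W$. Suppose that $t_1,\dots,t_s\in T$ lie outside $K(\zeta,m)$, where $m\ge2(s+1)^3$. Then $W(1+\sum c_it_i)\ne0$ for all scalars $c_i$.
\end{lemma}
\begin{proof}
Suppose not. Extend the field and replace $W$ by $W\cap V_\zeta$. By taking components in $V_\zeta$, we may discard the $t_i$ that move $\zeta$. So $\dim[X_\zeta,t_i]>m$ for all $i\geq1$. Let $I$ be the set of operators on $V_\zeta$ that annihilate $W$. It is a right ideal, closed under left multiplication by $Q$, and it contains $r=1+\sum c_it_i$. Put $t_0=1$.

Choose $e_1,\dots,e_s\in N$ successively so that
\begin{itemize}
\item[(a)] $e_i^{t_a}$ and $e_l^{t_b}$ commute on $V_\zeta$ whenever $l<i$ and $0\le a,b\le s$;
\item[(b)] the elements $z_i=[e_i,t_i]$ are linearly independent in $X_\zeta$.
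\end{itemize}
This is possible, since (a) imposes at most $s(s+1)^2$ linear conditions on the image of $e_i$ in $X_\zeta$, while $\dim[X_\zeta,t_i]>s(s+1)^2+s$.

The maps $\Lambda_i(x)=x-e_i^{-1}xe_i^{t_i}$ preserve $I$. By (a),
$$\Lambda_s\cdots\Lambda_1(t_a)=t_a\prod_{i=1}^s\bigl(1-(e_i^{t_a})^{-1}e_i^{t_i}\bigr).$$
This vanishes for $a\ge1$. Applying $\Lambda_s\cdots\Lambda_1$ to $r$, we obtain $\prod(1-z_i)\in I$.

By (b), for each $i$ there is $e\in Q$ which, on $V_\zeta$, commutes with all $z_l$ for $l\ne i$ and satisfies $z_i^e=\xi z_i$ for a scalar $\xi\ne1$. The map $x\mapsto e^{-1}xe-\xi x$ preserves $I$ and replaces the factor $1-z_i$ by $1-\xi$. After $s$ such steps we obtain $1\in I$, a contradiction.
\end{proof}

The last two lemmas concern modules over $\F_p$. Let $Q\le R\trianglelefteq T$. For $\theta\in V$ put
$$\varphi_R(\theta)=\max_\Delta\frac{|\Delta\cap\supp\theta|}{|\Delta|},$$
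where $\Delta$ runs over the $R$-orbits of weights.

\begin{lemma}\label{stab}
For each $\theta\in V$ there is an $h$-factor $M$ with
$$\rho_R\bigl(U(\St(\theta),M)\bigr)\ge\varphi_R(\theta)/2.$$
\end{lemma}
\begin{proof}
Put $H=\St(\theta)$ and let $\Delta$ attain the maximum defining $\varphi_R(\theta)$. By Lemma \ref{density}(2), it suffices to prove the inequality with $M$ equal to $N/N_0$ or $Q/C_Q(N)$.

If $N_0=1$, regard the weights as elements of $N^*$. Then $U(H,N)$ contains $\supp\theta$. Apply Lemma \ref{density}(1) to the line spanned by a weight in $\Delta$.

Let $N_0\ne1$, and put $U=U(H,N/N_0)$ and $U'=U(H,Q/C_Q(N))$. Regard $Y_\zeta=X_\zeta^*$ and $Y'_\zeta=(X'_\zeta)^*$ as subspaces of the duals of these two sections. Suppose that $\zeta\in\supp\theta$. For $x\in H\cap N$ and $e\in H\cap Q$, the element $[x,e]\in Z$ fixes $\theta$, so $\zeta([x,e])=1$. Thus the images of $H\cap N$ and $H\cap Q$ in $X_\zeta$ and $X'_\zeta$ are orthogonal. It follows that
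$$\dim(U\cap Y_\zeta)+\dim(U'\cap Y'_\zeta)\ge\dim X_\zeta .$$
Averaging over $\zeta\in\Delta$ and using Lemma \ref{density}(1), we get $\rho_R(U)+\rho_R(U')\ge\varphi_R(\theta)$.
\end{proof}

\begin{lemma}\label{sumset}
Let $U$ be a subspace of a nonzero $R$-submodule $W$ of $V$. Let $\sigma,\kappa>0$ and $0<\eta<1$ satisfy
$$\dim U\ge\sigma\dim W,\qquad\dim U\ge2\log(1/\eta),\qquad\rho_Q(U)\le\kappa .$$
Then $\varphi_R(\theta)>\sigma\eta/(13\kappa)$ for a proportion at least $1-\eta$ of the vectors $\theta\in U$.
\end{lemma}
\begin{proof}
Put $\gamma=\sigma\eta/(13\kappa)$ and $B=\{\theta\in U\mid\varphi_R(\theta)\le\gamma\}$. Suppose that $|B|\ge\eta|U|$. Then the subgroup $U'$ generated by $B$ has index at most $1/\eta$, so $\dim U'\ge\frac\sigma2\dim W$.

The set $B$ is symmetric and contains $0$. In the Cayley graph of $U'$ with respect to $B$, the translates of $B$ by every third vertex of a geodesic are disjoint. So the diameter of this graph is at most $3/\eta$. As $\varphi_R$ is subadditive, $\varphi_R\le3\gamma/\eta$ on $U'$.

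Let $\Sigma$ be the union of the supports of the vectors in $U'$. Each weight in $\Sigma$ lies in the support of at least half of these vectors. Hence $|\Sigma\cap\Delta|\le6\gamma|\Delta|/\eta$ for every $R$-orbit $\Delta$. The $Q$-module $W'\le W$ generated by $U'$ involves only weights from $\Sigma$, and the multiplicities of weights in $W$ are constant on $R$-orbits. Therefore $\dim W'\le6\gamma\dim W/\eta$. This gives $\rho_Q(U)\ge\dim U'/\dim W'\ge13\kappa/12$, a contradiction.
\end{proof}

\section{Theorem \ref{fthm}}
We prove a statement that serves for both theorems. Fix a set of primes $\pi$. Call a soluble group $T$ \emph{admissible} if its $k$th layer is a $\pi$-group for every odd $k$. Quotients of admissible groups are admissible.

In an admissible group $T$, choose a random Hall $\pi$-subgroup, and then a random tuple $g=(g_1,g_2,\dots)$ of its elements. For a word $u$ and a subgroup $H\le T$ put
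$$\mu_u(H)=\Pr\bigl(u(g)\in H\bigr).$$
This is unchanged when we factor out a normal subgroup contained in $H$. The distribution of $g$ is invariant under conjugation in $T$. Consequently, words that are conjugate in the free group give the same distribution of values.

\begin{proposition}\label{main}
There is an absolute constant $C$ such that $\mu_w(H)<\varepsilon$ whenever $w$ is a nontrivial reduced word of length $n$, $0<\varepsilon\le1$, and $H$ is a subgroup of depth at least $C\log^9(2n/\varepsilon)$ in an admissible group.
\end{proposition}

Theorem \ref{fthm} is the case where $\pi$ is the set of all primes and $H=1$. The proposition will follow from the next lemma, in which subgroups range over all admissible groups.

\begin{lemma}\label{step}
There is an absolute constant $C_1\geq1$ with the following property. Let $L$ and $j_0$ be positive integers, let $n\le2^L$ be a power of $2$, and let $\varepsilon_0\ge0$. Suppose that $\mu_v(H)\le\varepsilon_0$ for all nontrivial words $v$ of length at most $n/2$ and all $H$ of depth at least $j_0$. Then
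$$\mu_u(H)\le C_1L^3(n\varepsilon_0+2^{-L})$$
for all nontrivial words $u$ of length at most $n$ and all $H$ of depth at least $j_0+C_1L^4$.
\end{lemma}

Until this lemma is proved we keep its hypotheses, fix the reduced word $u$, and write $\mu=\mu_u$. Set
\begin{gather*}
\delta=n\varepsilon_0+2^{-L},\qquad m=2^{3L+1},\qquad f=f(m),\qquad\beta=2^{-2L-1},\\
s_0=2L+3,\qquad\eta=1/(4s_0),\qquad\kappa=\eta^2/1352 .
\end{gather*}
Fix $j\ge j_0+f+1$, and let $a_j$ be the supremum of $\mu(H)$ over all $H$ of depth at least $j$. Say that $H$ is \emph{$(x,y)$-good} if
$$\mu(H)\le(1-x)a_j+y\delta .$$

If $M$ is a $k$-factor with $k\ge j+2$, then $M^*$ is a faithful irreducible module for $T/C_T(M)$, a group of Fitting height $k-1$. The symbols $Q$, $K(\zeta,m)$ and $\supp$ will refer to this module. We write $\rho$ and $\varphi$ for $\rho_R$ and $\varphi_R$, where $R$ is the image of $T_j$.

\begin{lemma}\label{contract}
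Let $k\ge j+2$ be odd, let $M$ be a $k$-factor, and let $U=U(H,M)\ne0$.
\begin{itemize}
\item[(1)] We have $\mu(H)\le(1-\frac12\rho_Q(U))\,\mu(HT_{k-1})+\delta$.
\item[(2)] If $\varphi(\theta)\le\beta$ for some $0\ne\theta\in U$, then $\mu(H)\le\frac12\mu(HT_{k-1})+\delta$.
\end{itemize}
\end{lemma}
\begin{proof}
Passing to a quotient, we may assume that $M$ is a minimal normal subgroup. It is a $\pi$-group, so it lies in every Hall $\pi$-subgroup. Hence the distribution of $g$ is preserved when $g_1$ is multiplied by a random $b\in M$.

Write $u=y_1\cdots y_l$, where the $y_i$ are letters, and put $u_i=y_{i+1}\cdots y_l$ and $c=\lceil l/2\rceil$. After renaming and inverting variables we may assume that $y_c=x_1$. Then
$$u(g_1b,g_2,\dots)=u(g)\prod_{i\in I}\bigl(b^{u_i(g)}\bigr)^{\pm1}.$$
Here $I$ consists of the indices $i$ with $y_i=x_1$, taken with sign $+$, and those with $y_{i+1}=x_1^{-1}$, taken with sign $-$. No index is of both kinds, since $u$ is reduced. With these signs put
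$$r(g)=1+\sum_{i\in I,\ i\ne c}\pm v_i(g),\qquad v_i=u_i^{-1}u_c .$$
There are fewer than $n$ words $v_i$. Each is conjugate to a nontrivial word of length at most $n/2$, so the hypothesis of Lemma \ref{step} applies to it.

A functional $\theta\in M^*$ vanishes on the displayed product for all $b\in M$ if and only if $\theta r(g)=0$. It follows that
\begin{equation}\label{half}
Ur(g)\ne0\quad\text{implies}\quad\Pr\nolimits_b\bigl(u(g_1b,g_2,\dots)\in H\bigr)\le1/2 .
\end{equation}

(1) Let $W$ be a $Q$-submodule attaining $\rho_Q(U)$, and fix a weight $\zeta$ of $W$. By Lemma \ref{deep}, $K(\zeta,m)$ has depth at least $k-2-f\ge j_0$. So, outside an event of probability at most $n\varepsilon_0\leq\delta$, no $v_i(g)$ acts as an element of $K(\zeta,m)$. For such $g$ we have $Wr(g)\ne0$, by Lemma \ref{elim}.

Let $e$ be a random element of the preimage of $Q$ in $T_{k-1}$. Since $r(g^e)=e^{-1}r(g)e$, Lemma \ref{density}(3) shows that $Ur(g^e)\ne0$ with probability at least $\rho_Q(U)$. The tuple $g'=(g_1^eb,g_2^e,\dots)$ has the same distribution as $g$. Moreover, $u(g')\in H$ is possible only if $u(g)\in HT_{k-1}$. Now (1) follows from \eqref{half}.

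(2) By \eqref{half} it suffices to show that $\Pr(\theta r(g)=0)\le\delta$. Put $\Sigma=\supp\theta$. If $\theta r(g)=0$, then $\Sigma$ is covered by the sets $\Sigma v_i(g)$. Therefore
$$\Pr(\theta r(g)=0)\le\sum_i\E\,\frac{|\Sigma v_i(g)\cap\Sigma|}{|\Sigma|}.$$
Consider the complex permutation module on the set of weights. Decompose the characteristic function of $\Sigma$ into its isotypic components $\chi_\psi$, where $\psi$ runs over the irreducible characters of $T$. The distribution of $v_i(g)$ is invariant under conjugation, so by Schur's lemma
$$\E\,|\Sigma v_i(g)\cap\Sigma|\le\sum_\psi\|\chi_\psi\|^2\,\E\frac{|\psi(v_i(g))|}{\psi(1)} .$$
The components with $T_j\le\ker\psi$ have total squared norm $\sum_\Delta|\Sigma\cap\Delta|^2/|\Delta|\le\beta|\Sigma|$, the sum being over the $T_j$-orbits. For every other $\psi$, the group $T/\ker\psi$ has Fitting height at least $j$. Lemmas \ref{deep} and \ref{char} then bound the expectation on the right by $2^{-m/2}+\varepsilon_0\le\beta+\varepsilon_0$. Altogether, $\Pr(\theta r(g)=0)\le n(2\beta+\varepsilon_0)\le\delta$.
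\end{proof}

Lemma \ref{contract} is useful only if $HT_{k-1}$ still has large depth. Otherwise $H$ covers a long run of layers, and Lemma \ref{small} takes over.

\begin{lemma}\label{jump}
Let $k\ge j+f+5$. Suppose that $H$ does not cover the $k$th layer and that $T_j\le HT_{k-1}$. Then $H$ is $(1/2,2)$-good.
\end{lemma}
\begin{proof}
Let $l$ be the least of the numbers $k-1$ and $k$ for which $H$ does not cover the $l$th layer. Then $K=HT_l$ contains $T_j$. Take $M=T_l/B$ as in Lemma \ref{top} and put $U=U(H,M)$. This is a nonzero $K$-module, and $[U,T_{l-1}]=U$.

Let $K_0\trianglelefteq K$ be generated by the elements $y\in K$ with $\dim U(y-1)\le m$. By Lemma \ref{affine},
$$\mu(H)\le2^{-m}+\mu(K_0)\le\delta+\mu(K_0).$$
Let $j\le i\le j+3$. If $T_i\le K_0$, then $T_{l-1}\le K_0^{(f)}$, contrary to Lemma \ref{small}. So $T_i/(K_0\cap T_i)$ is a nontrivial soluble group. It has a nontrivial nilpotent quotient, and therefore $K_0$ does not cover the $i$th layer.

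Choose $i\in\{j+2,j+3\}$ odd, and an $i$-factor $M'$ that is not covered by $K_0$. Since $T_j$ normalizes $K_0$, the space $U'=U(K_0,M')$ is $T_j$-invariant. Hence $\rho_Q(U')=1$. Also $K_0T_{i-1}$ has depth $i-2\ge j$. Lemma \ref{contract}(1) now gives $\mu(K_0)\le a_j/2+\delta$.
\end{proof}

Let $W$ be a nonzero $T_j$-submodule of the dual of a $k$-factor, where $k>j$. Then $T_j^{(k-1-j)}$ acts nontrivially on $W$, so by Lemma \ref{newman} the dimension of $W$ is at least exponential in $k-j$. We can therefore fix $J_0=O(L)$, independent of $j$, such that $J_0\ge f+5$ and
\begin{equation}\label{dim}
\frac{\beta\eta}{52}\dim W\ge\max\{L,\,2\log(1/\eta)\}\qquad\text{whenever }k\ge j+J_0 .
\end{equation}

\begin{lemma}\label{cases}
Let $k\ge j+J_0$, let $M$ be a $k$-factor, and let $U=U(H,M)\ne0$.
\begin{itemize}
\item[(1)] Suppose that $k$ is odd. If $\rho_Q(U)\ge\kappa$, or if $\varphi(\theta)\le\beta$ for some $0\ne\theta\in U$, then $H$ is $(\kappa/2,2)$-good.
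\item[(2)] If $0\ne\theta\in U$ and $\St(\theta)$ is $(x,y)$-good, where $0\le x\le1$ and $y\ge2$, then $H$ is $(x/2,y)$-good.
\end{itemize}
\end{lemma}
\begin{proof}
If $T_j\le HT_{k-1}$, both claims follow from Lemma \ref{jump}. Otherwise $\mu(HT_{k-1})\le a_j$. Then (1) follows from Lemma \ref{contract}. For (2), Lemma \ref{affine} gives $\mu(H)\le\frac12\mu(HT_{k-1})+\frac12\mu(\St(\theta))$.
\end{proof}

Part (2) halves the gain $x$, so we can afford to use it only a bounded number of times. The next lemma passes to the preceding layer at a much smaller cost. Say that $H$ is \emph{$\sigma$-dense at level $k$} if $\rho(U(H,M))\ge\sigma$ for some $k$-factor $M$.

\begin{lemma}\label{up}
Let $k\ge j+J_0$, let $M$ be a $k$-factor, and let $U=U(H,M)$. Suppose that $\rho(U)\ge\sigma\ge\beta\eta/52$ and $\rho_Q(U)\le\kappa_0$. Suppose also that every subgroup which is $\sigma\eta/(26\kappa_0)$-dense at level $k-1$ is $(x,y)$-good, where $x,y\ge0$. Then $H$ is $((1-\eta)x,y+1)$-good.
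\end{lemma}
\begin{proof}
Let $W$ attain $\rho(U)$, and put $U_0=U\cap W$. For every $t\in T$,
$$|U(t-1)|^{-1}\le|U_0(t-1)|^{-1}=\Pr\nolimits_{\theta\in U_0}(\theta t=\theta).$$
So Lemma \ref{affine} gives $\mu(H)\le\E_{\theta\in U_0}\,\mu(\St(\theta))$. By \eqref{dim}, the vector $\theta=0$ contributes at most $2^{-L}\le\delta$. For $\theta\ne0$ the subgroup $\St(\theta)$ does not contain $T_{k-1}$, and hence $\mu(\St(\theta))\le a_j$.

By \eqref{dim} and Lemma \ref{sumset}, a proportion at least $1-\eta$ of the vectors $\theta\in U_0$ satisfy $\varphi(\theta)>\sigma\eta/(13\kappa_0)$. For these vectors, Lemma \ref{stab} shows that $\St(\theta)$ is $\sigma\eta/(26\kappa_0)$-dense at level $k-1$, and so it is $(x,y)$-good. The result follows.
\end{proof}

\begin{lemma}\label{dense}
Let $0\le s\le s_0$, and let $k\ge j+J_0+2s$ be even. If $H$ is $2^{1-s}$-dense at level $k$, then $H$ is $((1-\eta)^{2s}\kappa/2,\,2s+2)$-good.
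\end{lemma}
\begin{proof}
We use induction on $s$. The case $s=0$ is vacuous, since $\rho\le1$. Let $s\ge1$, and put $\sigma=2^{1-s}\ge\beta/2$.

Consider a subgroup $H'$ that is $\sigma\eta/26$-dense at the odd level $k-1$, and let $U'$ be the corresponding annihilator. If $\rho_Q(U')\ge\kappa$, then $H'$ is $(\kappa/2,2)$-good by Lemma \ref{cases}(1). Otherwise we apply Lemma \ref{up} with $\kappa_0=\kappa$. The density that it requires at level $k-2$ is $\sigma\eta^2/(676\kappa)=2\sigma$, so the induction hypothesis is available. In either case $H'$ is $((1-\eta)^{2s-1}\kappa/2,\,2s+1)$-good. It remains to apply Lemma \ref{up} to $H$, with $\kappa_0=1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{step}]
Put $J=J_0+2s_0+2$ and $y=2s_0+2$. We have $2^{1-s_0}=\beta/2$ and $(1-\eta)^{2s_0}\ge1/2$. So by Lemma \ref{dense}, a subgroup that is $\beta/2$-dense at an even level $k\ge j+J-2$ is $(\kappa/4,y)$-good.

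Suppose that $H$ fails to cover a $k$-factor $M$, where $k\ge j+J-1$ is odd. Choose $0\ne\theta\in U(H,M)$. If $\varphi(\theta)\le\beta$, then $H$ is $(\kappa/2,2)$-good by Lemma \ref{cases}(1). If not, then $\St(\theta)$ is $\beta/2$-dense at level $k-1$, by Lemma \ref{stab}, and Lemma \ref{cases}(2) applies. In both cases $H$ is $(\kappa/8,y)$-good.

Suppose next that $H$ fails to cover a $k$-factor $M$, where $k\ge j+J$ is even. Choose $0\ne\theta\in U(H,M)$. By Lemma \ref{stab}, $\St(\theta)$ fails to cover a $(k-1)$-factor. By the previous paragraph and Lemma \ref{cases}(2), $H$ is $(\kappa/16,y)$-good.

A subgroup of depth $k\geq2$ fails to cover a $k$-factor, by Lemma \ref{top}. We have therefore shown that
$$a_{j+J}\le(1-\kappa/16)\,a_j+y\delta\qquad\text{for all }j\ge j_0+f+1 .$$
Here $f$, $J$ and $y$ are $O(L)$, and $1/\kappa=O(L^2)$. Apply the inequality $\lceil16L/\kappa\rceil$ times, starting from $a_j\le1$. At depth $j_0+O(L^4)$ we obtain the bound $2^{-L}+16y\delta/\kappa=O(L^3\delta)$.
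\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Put $t=\lceil\log n\rceil$ and let $L\ge t$ be a positive integer. Apply Lemma \ref{step} to the lengths $1,2,4,\dots,2^t$ in turn. For length $1$ its hypothesis is vacuous, and we take $j_0=1$ and $\varepsilon_0=0$. We find that
$$\mu_w(H)\le(2^{t+1}C_1L^3)^{t+1}\,2^{-L}$$
whenever $H$ has depth at least $1+(t+1)\lceil C_1L^4\rceil$.

Let $\lambda=\log(2n/\varepsilon)\ge1$, so that $t+1\le2\lambda$. Take $L=\lceil C_2\lambda^2\rceil$, where $C_2$ is a sufficiently large absolute constant. Then the right-hand side is at most $2^{-\lambda}<\varepsilon$, and the required depth is $O(\lambda^9)$.
\end{proof}

\section{Theorem \ref{pthm}}
It remains to pass from a $p$-soluble group to an admissible one without changing the Sylow $p$-subgroup.

For a $p$-soluble group $G$ put $G_{(1)}=O^{p'}(G)$. Let $G_{(i+1)}$ be $O^p(G_{(i)})$ for odd $i$, and $O^{p'}(G_{(i)})$ for even $i$. This series is preserved by epimorphisms, and $Y\le G$ implies $Y_{(i)}\le G_{(i)}$. The $p$-length of $G$ is at least $l\geq1$ if and only if $G_{(2l-1)}\ne1$.

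\begin{lemma}\label{reduce}
Let $G$ be a $p$-soluble group of $p$-length $l\ge1$, and let $P$ be a Sylow $p$-subgroup of $G$. Let $T$ be minimal among the subgroups of $p$-length $l$ that contain $P$. Then $T=T_{(1)}$, and $T_{(i)}/T_{(i+1)}$ has prime power order for every even $i<2l$.
\end{lemma}
\begin{proof}
The first claim is immediate. Fix an even $i<2l$. The normal subgroups of $T_{(i+1)}$ whose $p$-length is smaller than that of $T_{(i+1)}$ generate a proper subgroup, which contains $T_{(i+2)}$. So there is $D\trianglelefteq T$ containing all of them such that $E=T_{(i+1)}/D$ is a nontrivial elementary abelian $p$-group.

Use bars for images modulo $T_{(i+1)}$. Put $K=\bar T_{(i)}$ and $R=\bar P\cap\bar T_{(i-1)}$. Then $K$ is a $p'$-group and $\bar T_{(i-1)}=KR$. Since $KR$ has no nontrivial $p'$-quotient, $K=[K,R]$. Since $T_{(i)}$ has no nontrivial $p$-quotient, $K$ acts nontrivially on $E$.

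For each prime $q$ choose a $\bar P$-invariant Sylow $q$-subgroup $Q$ of $K$. These subgroups generate $K$, and $R$ does not centralize $K/C_K(E)$. So we can fix $Q$ such that $[Q,R]$ acts nontrivially on $E$. Let $Y$ be the preimage in $T$ of $N_{\bar T}(QR)$. Then $P\le Y$. Sylow's theorem, applied first in $K$ and then in $N_{KR}(Q)$, shows that all $\bar T$-conjugates of $QR$ are $K$-conjugate. Hence $YT_{(i)}=T$.

It follows that the image of $Y_{(i-1)}$ is a normal subgroup of $\bar Y\cap KR$ containing a Sylow $p$-subgroup of $KR$. So it contains $R$, and therefore also $[Q,R]$. As $[Q,R]$ is a $p'$-group, it lies in the image of $Y_{(i)}$. Thus $Y_{(i)}$ acts nontrivially on $E$.

If $Y_{(i+1)}\le D$, then $Y_{(i)}D/D$ is a normal $p'$-subgroup of $Y/D$, and so it centralizes $E$. Hence $Y_{(i+1)}\not\le D$. Since $Y_{(i+1)}$ is normal in $T_{(i+1)}$, these two groups have the same $p$-length. Therefore $Y$ has $p$-length $l$, and $Y=T$ by minimality. Now $QR$ is a normal subgroup of $p'$-index in $KR$, which forces $K=Q$.
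\end{proof}

\begin{proof}[Proof of Theorem \ref{pthm}]
Let $G$ have $p$-length $l\ge1$, and take $T$ as in Lemma \ref{reduce}. The subgroup $T_{(2l)}$ is a $p'$-group. So $S=T/T_{(2l)}$ is a soluble group whose Sylow $p$-subgroups are isomorphic to $P$.

The factors $S_{(i)}/S_{(i+1)}$ are nilpotent. The group $S_{(i)}$ has no nontrivial $p'$-quotient for odd $i$, and no nontrivial $p$-quotient for even $i$. Hence the subgroups $S_{(i)}$ form the lower Fitting series of $S$. Thus $S$ is admissible for $\pi=\{p\}$, and its trivial subgroup has depth $2l-1$. Since $\mu_w(1)=\Pr_w(P)\ge\varepsilon$, Proposition \ref{main} gives $2l-1<C\log^9(2n/\varepsilon)$.
\end{proof}

\begin{thebibliography}{00}
\bibitem{Abert} M. Ab\'ert, Group laws and free subgroups in topological groups, \textit{Bull. London Math. Soc.} \textbf{37} (2005), 525--534.

\bibitem{AS} C. Acciarri, P. Shumyatsky, On finite groups in which coprime commutators are covered by few cyclic subgroups, \textit{J. Algebra} \textbf{407} (2014), 358--371. Lemma numbers refer to the arXiv version.

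\bibitem{Br1} E.\,G. Bryukhanova, The $2$-length and $2$-period of a finite solvable group, \textit{Algebra i Logika} \textbf{18} (1979), 9--31.

\bibitem{Br2} E.\,G. Bryukhanova, Connection between the $2$-length and the derived length of a Sylow $2$-subgroup of a finite solvable group, \textit{Math. Notes} \textbf{29} (1981), 85--90.

\bibitem{FLP1} F. Fumagalli, F. Leinen, O. Puglisi, An upper bound for the nonsolvable length of a finite group in terms of its shortest law, arXiv:2101.09119.

\bibitem{FLP2} F. Fumagalli, F. Leinen, O. Puglisi, The Fitting height is bounded by a function of the exponent, arXiv:2110.08852.

\bibitem{HH} P. Hall, G. Higman, On the $p$-length of $p$-soluble groups and reduction theorems for Burnside's problem, \textit{Proc. London Math. Soc.} (3) \textbf{6} (1956), 1--42.

\bibitem{Kh} E.\,I. Khukhro, Problems of bounding the $p$-length and Fitting height of finite soluble groups, \textit{J. Sib. Fed. Univ. Math. Phys.} \textbf{6} (2013), 462--478.

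\bibitem{Kour} E.\,I. Khukhro, V.\,D. Mazurov (eds.), \textit{Unsolved Problems in Group Theory. The Kourovka Notebook}, arXiv:1401.0300.

\bibitem{KS} E.\,I. Khukhro, P. Shumyatsky, Nonsoluble and non-$p$-soluble length of finite groups, \textit{Israel J. Math.} \textbf{207} (2015), 507--525.

\bibitem{Newman} M.\,F. Newman, The soluble length of soluble linear groups, \textit{Math. Z.} \textbf{127} (1972), 59--70.

\bibitem{Segal} D. Segal, Remarks on profinite groups having few open subgroups, arXiv:1304.3893.
\end{thebibliography}
\end{document}
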